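\documentclass[12pt]{amsart}
\usepackage[top=1in, bottom=1.25in, left=1in, right=1in]{geometry}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\mcg}{\mathrm{Mod}}
\newcommand{\aut}{\mathrm{Aut}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\numberwithin{equation}{section}

\title[Geometric representations of Artin groups]{Faithful geometric representations of Artin groups of large type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every Artin group of large type embeds in the mapping class group of a compact surface, with the standard generators acting as multitwists. The same holds for every Artin group in which no three standard generators have labels $2,p,q$ with $3\le p,q<\infty$. It follows that all these groups are residually finite and that their parabolic subgroups are separable.
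\end{abstract}

\maketitle

\section{Introduction}
For a compact surface $\Sigma$ we write $\mcg(\Sigma,\partial\Sigma)$ for the group of homeomorphisms that restrict to the identity on $\partial\Sigma$, taken up to isotopy relative to $\partial\Sigma$. The symbols $S_{g,1}$ and $N_{g,1}$ stand for the orientable and the nonorientable surface of genus $g$ with one boundary component, and $\mcg(S_g)$ is the mapping class group of the closed oriented surface of genus $g$.

Let $V$ be a finite set, and suppose that every pair of distinct elements $s,t\in V$ has a \emph{label} $m_{st}=m_{ts}\in\{2,3,\dots,\infty\}$. The corresponding \emph{Artin group} is
\[A=\big\langle V\ \big|\ \underbrace{sts\cdots}_{m_{st}}=\underbrace{tst\cdots}_{m_{st}}\quad\textrm{whenever } m_{st}<\infty\big\rangle.\]
For $J\subset V$ we denote by $A_J$ the subgroup generated by $J$. The conjugates of these subgroups are called \emph{parabolic}. The group $A$ is \emph{of large type} if all labels are at least $3$ \cite{AS}.

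Homomorphisms from a group to mapping class groups are known as its \emph{geometric representations}. For braid groups and surfaces of small genus they were classified by Castel \cite{Castel}, by Chen and Mukherjea \cite{CM} and, in the nonorientable case, by Stukow and Szepietowski \cite{SS}. For other Artin groups it is a long-standing problem to decide whether there is a faithful geometric representation at all (see \cite{Waj,WajProb}). The answer is positive for types $A_n$ and $D_n$ \cite{BH,PV}, for type $\widetilde{A}_n$ (see \cite{Ryffel}), and for right-angled Artin groups \cite{CP,Koberda}. On the other hand, natural representations by Dehn twists often have a kernel \cite{Lab}, and in types $E_6$, $E_7$ and $E_8$ they always do \cite{Waj}. Crisp and Paris \cite{CP} represented an arbitrary Artin group by multitwists, and proved injectivity on the subgroup generated by the squares of the standard generators.

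A group with a faithful geometric representation is residually finite, and residual finiteness of Artin groups is itself a well-known open problem. It holds for spherical type \cite{CW,Digne}, for even Artin groups of FC type \cite{BMP}, and for some further classes built by amalgamation, such as those whose finite labels form a forest \cite{BJP}. Jankiewicz \cite{Jan} proved it for most groups of large type with three generators, and for certain groups with more generators. Mangioni and Sisto \cite{MS} obtained it for large and hyperbolic type, conditionally on the residual finiteness of certain hyperbolic groups. (A hyperbolic group that is not residually finite has since been announced \cite{OAI}.) To our knowledge, both problems have remained open even for four generators with all labels equal to $3$.

In this paper we solve both problems for all Artin groups of large type. More generally, we do so under the following condition.
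\begin{equation}\tag{$*$}\label{star}
\textrm{There are no $s,w,x\in V$ with $m_{sx}=2$ and $3\le m_{sw},m_{wx}<\infty$.}
\end{equation}
Besides large type, this covers the right-angled groups, the even groups of FC type, the groups of sufficiently large type of Holt and Rees \cite{HR}, and all triangle-free Artin groups, that is, those in which every three generators include a pair with label $\infty$.

\subsection{The multitwist representation}\label{sub:plumbing}
All curves are simple and closed. A sequence of curves $(c_1,\dots,c_k)$ is a \emph{chain of length $k$} if consecutive curves cross in exactly one point and all other pairs are disjoint.

Consider a finite family of curves in general position on a compact oriented surface $\Sigma$, such that $\Sigma$ is a regular neighbourhood of their union. We allow $\Sigma$ to be disconnected. Suppose that each curve has a \emph{colour} in $V$ and that every colour occurs. A curve of colour $s$ is called an \emph{$s$-curve}. A crossing of an $s$-curve and a $t$-curve is a \emph{joint} if $m_{st}<\infty$. Suppose that every other crossing is declared to be an \emph{exit} of one of its two curves and an \emph{entrance} of the other. Suppose finally that each curve has one marked point, which is not a crossing and which we also count among its entrances.

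\begin{defi}\label{def:plumbing}
These data form a \emph{plumbing} for $A$ if the following conditions hold.
\begin{enumerate}
\item[(P1)] Two curves are disjoint if their colours are equal or have label $2$.
\item[(P2)] If $3\le m_{st}<\infty$, then the curves of colours $s$ and $t$ form a disjoint union of chains of length $m_{st}-1$.
\item[(P3)] If $m_{sx}=\infty$, then every $s$-curve $c$ has an exit leading to an $x$-curve. Moreover, there is such an exit in every subarc of $c$ that connects a joint with another joint or with an entrance.
\end{enumerate}
\end{defi}
Condition (P3) is empty when all labels are finite. Every Artin group has a plumbing (Lemma \ref{lem:exist}), and a plumbing determines the \emph{multitwist representation}
\[\rho\colon A\to\mcg(\Sigma,\partial\Sigma),\qquad \rho(s)=\prod_{c\ \textrm{of colour}\ s}T_c,\]
where $T_c$ is the right-handed Dehn twist about $c$. Apart from the treatment of infinite labels, this is the construction of Crisp and Paris \cite{Crisp,CP}.

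For each curve $c$ we let $\delta_c$ be a short arc with ends on $\partial\Sigma$ that crosses $c$ at its marked point and meets no other curve. We call it the \emph{test arc} of $c$. Arcs are always considered up to homotopy relative to their ends.

\subsection{The main theorems}

\begin{theorem}\label{thm:main}
Let $A$ be an Artin group satisfying \eqref{star}. Then the multitwist representation of every plumbing for $A$ is faithful. More precisely, for every $J\subset V$, an element $h\in A$ belongs to $A_J$ if and only if $\rho(h)$ fixes the test arcs of all curves whose colour is not in $J$.
\end{theorem}

\begin{theorem}\label{thm:embed}
Let $A$ be an Artin group satisfying \eqref{star}, for instance an Artin group of large type. For all sufficiently large $g$, the group $A$ embeds in each of the groups $\mcg(S_{g,1},\partial S_{g,1})$, $\mcg(N_{g,1},\partial N_{g,1})$, $\mcg(S_g)$ and $\aut(F_{2g})$, where $F_{2g}$ is free of rank $2g$.
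\end{theorem}

\begin{example}
Take $n$ curves in general position on an oriented surface, any two of which cross exactly once. Their regular neighbourhood is a plumbing. By Theorem \ref{thm:main}, the twists about these curves generate in its mapping class group the group
\[\langle \sigma_1,\dots,\sigma_n\mid \sigma_i\sigma_j\sigma_i=\sigma_j\sigma_i\sigma_j\ \textrm{ for all } i\ne j\rangle.\]
\end{example}

Recall that a subgroup is \emph{separable} if it is an intersection of subgroups of finite index.

\begin{theorem}\label{thm:app}
Let $A$ be an Artin group satisfying \eqref{star}. Then
\begin{enumerate}
\item $A$ is residually finite, and every parabolic subgroup of $A$ is separable;
\item for every prime $p$, some subgroup of finite index in $A$ is residually a finite $p$-group;
\item $A$ is Hopfian and $\aut(A)$ is residually finite.
\end{enumerate}
\end{theorem}

\begin{rem}
Theorem \ref{thm:main} is false without a hypothesis such as \eqref{star}, as type $E_6$ shows \cite{Waj}. We prove nothing about groups that violate \eqref{star}. In particular, we do not decide whether the Artin group of type $E_6$ has a faithful geometric representation of some other kind.
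\end{rem}

\subsection{Comparison with the case of braid groups}
Stukow and Szepietowski \cite{SS}, following \cite{Castel,CM}, start with a representation and recover a chain of curves from it. They label the curves of the canonical reduction systems by generators, cut the surface along them, and control the pieces by Nielsen--Thurston theory and by studying the arcs in which other curves cross the pieces. Our problem goes in the opposite direction: we start with a labelled system of chains and recover information about a group element from its action.

If $3\le m_{st}<\infty$, then a power of $\rho(st)$ is a multitwist about the boundaries of the regular neighbourhoods of the chains of colours $s$ and $t$. So the non-peripheral curves among these boundaries form the canonical reduction system of $\rho(st)$. We cut along these boundaries. A path in $\Sigma$ falls into arcs, on which $\langle s,t\rangle$ acts independently, and Nielsen--Thurston theory determines the stabilisers of the arcs that matter to us.

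The idea of proving injectivity by following paths in the union of the curves is due to Crisp and Paris \cite{CP}. There every twist occurs to a power of absolute value at least $2$, so that one can treat one generator at a time. This is not possible for the whole Artin group, because of the braid relations. Our main innovation is to treat a maximal subword in two generators in a single step, and to find a feature of paths that every such step reproduces. The feature is a complete turn around one curve, which we call a \emph{circuit}. We cannot predict on which curve of the chain the new circuit lies, nor even its colour. Condition \eqref{star} ensures that either colour will do.

\subsection{Outline of the paper}
Section \ref{sec:preli} contains elementary facts about words, the construction of plumbings, and a description of the group generated by the two multitwists of a chain. In Section \ref{sec:paths} we describe the action of $A$ on paths and introduce circuits. In Section \ref{sec:chain} we prove that a subword in two generators turns a circuit into a new circuit. The proof of Theorem \ref{thm:main} is completed by an induction in Section \ref{sec:finish}. Theorems \ref{thm:embed} and \ref{thm:app} are deduced in Section \ref{sec:app}.

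%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{sec:preli}

\subsection{Geodesic words}
A \emph{syllable} is a power $s^k$ with $s\in V$ and $k\ne0$, and a \emph{word} is a finite sequence of syllables. For $h\in A$ we denote by $|h|$ the least number of syllables in a word representing $h$. A word with this number of syllables is \emph{geodesic}. A word \emph{ends with $s$} if its rightmost syllable is a power of $s$. Our groups act on the left, so this is the syllable that acts first.

We say that $h$ is \emph{$s$-reduced} if no geodesic word for $h$ ends with $s$. The identity is $s$-reduced for every $s$.

\begin{lemma}\label{lem:words}
Let $h\in A$, and suppose that $h$ has a geodesic word ending with $x$.
\begin{enumerate}
\item Write $h=h'x^k$, where $x^k$ is the last syllable of this word. Then $h'$ is $x$-reduced. If $h$ is $s$-reduced and $m_{sx}=2$, then $h'$ is $s$-reduced.
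\item If $h$ is $s$-reduced, then $h=h'g$, where $|h'|<|h|$, the element $h'$ is both $s$-reduced and $x$-reduced, and $g$ is an $s$-reduced element represented by a nonempty geodesic word in $s$ and $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A geodesic word for $h'$ ending with $x$ would give a word for $h$ with fewer than $|h|$ syllables. If $m_{sx}=2$, then a geodesic word for $h'$ ending with $s$ would give, after exchanging the last two syllables, a geodesic word for $h$ ending with $s$.

(2) Among the geodesic words for $h$ choose one whose terminal subword in $s$ and $x$ has as many syllables as possible. This subword is nonempty. Let $g$ be the element it represents, and let $h'$ be represented by the rest of the word. Any geodesic word for $h'$ followed by any geodesic word for $g$ is a geodesic word for $h$. Hence $g$ is $s$-reduced because $h$ is, and $h'$ is $s$-reduced and $x$-reduced by maximality.
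\end{proof}

\subsection{Existence of plumbings}
\begin{lemma}\label{lem:exist}
Every Artin group has a plumbing, and for every plumbing the formula in Section \ref{sub:plumbing} defines a homomorphism.
\end{lemma}
\begin{proof}
Let $N$ be a positive integer divisible by $m_{st}-1$ for every finite label. Take $N$ disjoint circles of each colour. On each circle choose an interval, called its gate, and put the marked point inside it.

For each pair with $3\le m_{st}<\infty$, arrange the $2N$ circles of colours $s$ and $t$ into alternating sequences of length $m_{st}-1$, half of them beginning with $s$ and half with $t$. Identify a point of each circle with a point of the next one, always using new points outside the gates. These are the joints.

The gate and the joints of a circle of colour $s$ have finitely many complementary intervals. For each of these intervals and each $x$ with $m_{sx}=\infty$, choose a new point in the interval and identify it with a new point in the gate of some circle of colour $x$. Declare it to be an exit of the first circle and an entrance of the second. Finally, thicken the circles to oriented annuli and plumb the annuli at the identified points, respecting orientations. Conditions (P1) and (P2) hold by construction. All entrances lie in gates, so a subarc as in (P3) contains one of the complementary intervals, and (P3) holds too.

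It remains to check the relations. If $m_{st}=2$, then $\rho(s)$ and $\rho(t)$ commute by (P1). If $3\le m=m_{st}<\infty$, it suffices by (P2) to consider one chain of length $m-1$. Its twists satisfy the relations of the braid group on $m$ strands. In that group, let $a$ and $b$ be the products of the generators of odd and of even index. It is well known that both products $aba\cdots$ and $bab\cdots$ of $m$ factors equal the Garside element (see \cite{Crisp}).
\end{proof}

\subsection{The group of a chain}\label{sub:dihedral}
Let $3\le m<\infty$. Let $Y$ be a regular neighbourhood of a chain of length $m-1$ whose curves are coloured alternately by $s$ and $t$. The surface $Y$ has positive genus. The Artin group $G$ with generators $s,t$ and label $m$ acts on $Y$ by the multitwist representation. Its centre $Z$ is infinite cyclic, generated by $(st)^m$ if $m$ is odd and by $(st)^{m/2}$ if $m$ is even. Put $\lambda=2\cos(\pi/m)$. We need three classical facts (see also \cite{Lein}).

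\begin{enumerate}
\item[(F1)] The element $(st)^{2m}$ acts as $\prod_d T_d^{\,j}$ for some $j>0$, where $d$ runs over the components of $\partial Y$. This is the chain relation \cite[Proposition 4.12]{FM}.
\item[(F2)] There is a homomorphism $G\to\mathrm{PSL}_2(\R)$, $g\mapsto\bar g$, with
\[\bar s=\begin{pmatrix}1&\lambda\\0&1\end{pmatrix},\qquad \bar t=\begin{pmatrix}1&0\\-\lambda&1\end{pmatrix},\]
such that $g$ is pseudo-Anosov on the interior of $Y$ whenever $|\mathrm{tr}\,\bar g|>2$. This is Thurston's construction \cite{Thurston}, \cite[Theorem 14.1]{FM}. Here $\lambda$ appears as the largest eigenvalue of the adjacency matrix of the chain.
\item[(F3)] If $\bar g$ is upper triangular, then $g\in Z\langle s\rangle$.
\end{enumerate}

For completeness we recall why (F3) holds. Let $Q=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $R=\bar sQ$. By a theorem of Hecke \cite{Hecke}, the subgroup of $\mathrm{PSL}_2(\R)$ generated by $\bar s$ and $Q$ is $\langle Q\rangle*\langle R\rangle\cong\Z_2*\Z_m$, and its upper triangular elements are the powers of $\bar s$. We have $\bar t=Q\bar sQ$ and $\bar s\bar t=R^2$. If $m$ is odd, then $G/Z\cong\Z_2*\Z_m$ with free factors generated by $(st)^{(m-1)/2}s$ and $st$, and these elements map to $Q$ and $R^2$. If $m$ is even, then $G/Z\cong\Z*\Z_{m/2}$ with free factors generated by $s$ and $st$. These elements map to $RQ$ and $R^2$, which generate a subgroup $\Z*\Z_{m/2}$ of index $2$. In both cases the kernel of $g\mapsto\bar g$ is $Z$, and (F3) follows.

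In the next lemma the two ends of the arc are allowed to coincide. An arc is \emph{essential} if it cannot be homotoped into $\partial Y$.

\begin{lemma}\label{lem:stab}
Let $\beta$ be an essential simple arc in $Y$ with ends on $\partial Y$, disjoint from the $s$-curves. If $g\in G$ and $g\beta=\beta^{\pm1}$, then $g\in\langle s\rangle$. The same holds with $t$ in place of $s$.
\end{lemma}
\begin{proof}
The two colours play symmetric roles, so it is enough to prove the first statement. Let $K$ be the subgroup of $G$ that preserves $\{\beta,\beta^{-1}\}$. It contains $s$ and $g$.

Since $\beta$ is essential and $Y$ has positive genus, the boundary of a regular neighbourhood of $\beta\cup\partial Y$ contains a curve that is neither trivial nor peripheral. Hence no element of $K$ is pseudo-Anosov. If $\bar g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, then $\bar g\bar s^k$ has trace $a+d+k\lambda c$. By (F2) this is bounded in $k$, so $c=0$. By (F3) we have $g=zs^k$ for some $k$ and some $z\in Z\cap K$.

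Suppose that $z\ne1$. Then $\beta$ is fixed by a nontrivial power of $(st)^{2m}$. By (F1) this power maps $\beta$ to $u^j\beta v^{-j}$, where $j\ne0$ and $u,v$ are suitably oriented boundary loops at the ends of $\beta$. Thus $u^j=\beta v^j\beta^{-1}$. As $\chi(Y)<0$, the stabilisers in $\pi_1(Y)$ of distinct boundary components of the universal cover of $Y$ intersect trivially. So a lift of $\beta$ has both ends on one boundary component, and $\beta$ is not essential. This contradiction shows that $g=s^k$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Paths and circuits}\label{sec:paths}
From now on we fix a plumbing $\Sigma$ for $A$. We give the test arcs an auxiliary colour $\circ\notin V$ and put $m_{s\circ}=\infty$ for all $s\in V$. Condition (P3) continues to refer to colours in $V$ only.

Let $\Lambda$ be the union of all curves and test arcs. It is a graph, whose vertices are the crossings, the marked points and the ends of the test arcs. Each edge has the colour of the curve or test arc containing it. By a \emph{path} we mean a nonconstant reduced edge path in $\Lambda$ that begins and ends at ends of test arcs. Since $\Sigma$ deformation retracts to $\Lambda$, each nontrivial homotopy class of arcs between such points contains exactly one path. Therefore $A$ acts on the set of paths through $\rho$. We write this action as $\gamma\mapsto h\gamma$.

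\subsection{Cutting along a subsurface}
For $J\subset V$ let $\Lambda_J$ be the union of the curves with colours in $J$, and let $\Sigma_J$ be a thin regular neighbourhood of $\Lambda_J$ in the interior of $\Sigma$. Every element of $A_J$ acts by a homeomorphism supported in $\Sigma_J$.

A path $\gamma$ meets $\Sigma_J$ in finitely many arcs with ends on $\partial\Sigma_J$. They correspond to the subpaths $e\,\alpha\,e'$ of $\gamma$ in which $e$ and $e'$ are edges not contained in $\Lambda_J$, and $\alpha$ is a reduced edge path in $\Lambda_J$, possibly constant. The arc starts where $e$ enters $\Sigma_J$ and ends where $e'$ leaves it. We call $\alpha$ the \emph{core} of the arc. More generally, any arc in $\Sigma_J$ between these two points has a core, namely the reduced edge path obtained by retracting it to $\Lambda_J$. An arc is determined by its ends and its core.

\begin{lemma}\label{lem:cut}
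For $g\in A_J$, the path $g\gamma$ is obtained from $\gamma$ by replacing the core of each arc of $\gamma\cap\Sigma_J$ with the core of its image under $g$. In particular, no edge of $\gamma$ outside $\Lambda_J$ is cancelled.
\end{lemma}
\begin{proof}
The edge path obtained by these replacements is in the right homotopy class, so we have to show that it is reduced. The new cores are reduced, and an edge in $\Lambda_J$ cannot cancel with an edge outside $\Lambda_J$. Thus a cancellation could only occur if, for some subpath $e\,\alpha\,e'$, the new core is constant and $e'$ is the reverse of $e$. In this case the corresponding arc is a loop in $\Sigma_J$. It is homotopically nontrivial because $\gamma$ is reduced. Its image under a homeomorphism of $\Sigma_J$ is also nontrivial, so the new core is not constant.
\end{proof}

\subsection{Circuits}
Let $P$ be a vertex on a curve or test arc $c$. A path \emph{passes straight through $P$ along $c$} if it contains two consecutive edges of $c$ that meet at $P$.

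\begin{defi}\label{def:circuit}
A \emph{circuit} in a path is a subpath of the form $e\,c^k\,e'$, where
\begin{enumerate}
\item $c^k$ runs $|k|\ge1$ times around a curve $c$, starting and ending at a vertex $P$;
\item $P$ is a joint or an entrance of $c$;
\item $e$ and $e'$ are edges of the other curve or test arc through $P$.
\end{enumerate}
The circuit has \emph{type} $(s,w)$ if $c$ has colour $s$ and $e,e'$ have colour $w$.
\end{defi}
The edges $e$ and $e'$ may meet $c$ from the same side or from opposite sides. Note that $m_{sw}\ge3$ by (P1), and that a circuit passes straight along $c$ through every vertex of $c$ other than $P$.

The following notion is needed only when there are infinite labels.

\begin{defi}
A path is \emph{open at $s$} if for every $x\in V$ with $m_{sx}=\infty$ it passes straight, along some $s$-curve, through an exit of that curve leading to an $x$-curve.
\end{defi}

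\begin{lemma}\label{lem:basic}
Let $\gamma$ be a path, let $s,x\in V$ and let $k\ne0$.
\begin{enumerate}
\item Suppose that $\gamma$ passes straight along a curve or test arc of colour $w$ through its intersection point $P$ with an $x$-curve $d$. If $P$ is a joint or an entrance of $d$, then $x^k\gamma$ contains a circuit of type $(x,w)$.
\item The path $\gamma$ is open at $s$ if it contains a circuit of type $(s,w)$ for some $w$. It is also open at $s$ if it contains a nonconstant subpath on an $s$-curve that starts at a joint or an entrance and ends at a joint.
\item Suppose that $m_{sx}=2$. If $\gamma$ contains a circuit of type $(s,w)$, then so does $x^k\gamma$. If $\gamma$ is open at $s$, then so is $x^k\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Apply Lemma \ref{lem:cut} with $J=\{x\}$. At $P$ the path crosses the annulus around $d$ in an arc with constant core. The image of this arc under $x^k$ has core $d^{\pm k}$.

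(2) A subpath on a curve never changes direction, so it passes straight through all its interior vertices. If its two ends coincide and are not at an exit, then it passes through all exits of the curve. If its ends are distinct and as described, then it contains a subarc as in (P3). In both cases the claim follows from (P3).

(3) The $x$-curves are disjoint from the $s$-curves. So by Lemma \ref{lem:cut}, a subpath all of whose interior vertices lie on an $s$-curve, and which has at least one such vertex, survives in $x^k\gamma$. This applies to a circuit on an $s$-curve and to a straight passage along an $s$-curve.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Arcs in the neighbourhood of a chain}\label{sec:chain}
The goal of this section is the following proposition, which is the main step in the proof of Theorem \ref{thm:main}.

\begin{prop}\label{prop:block}
Let $\gamma$ be a path containing a circuit of type $(s,w)$. Let $t\in V\setminus\{s,w\}$ be such that $3\le m_{st}<\infty$. Suppose that $g\in A$ is $s$-reduced and is represented by a nonempty geodesic word in $s$ and $t$. Then $g\gamma$ contains a circuit of type $(s,t)$ or $(t,s)$, and $g\gamma$ is open at $s$ and at $t$.
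\end{prop}

We keep the assumptions of the proposition throughout this section. Let $e\,c^k\,e'$ be the given circuit and let $P$ be its base vertex. By (P2), the curve $c$ belongs to a chain $(c_1,\dots,c_{m-1})$ of colours $s$ and $t$, where $m=m_{st}$. Say $c=c_i$. Let $Y$ be the component of $\Sigma_{\{s,t\}}$ containing this chain.

Since $w\notin\{s,t\}$, the edges $e$ and $e'$ do not belong to the chain, and $c$ is the only curve of the chain that contains $P$. So the circuit determines an arc $\alpha$ of $\gamma\cap Y$ with core $c^k$. The curve or test arc of colour $w$ through $P$ crosses $Y$ there in a short arc $\delta$, and each end of $\alpha$ is an end of $\delta$. The arc $\delta$ is disjoint from the $t$-curves, and it is essential because it crosses $c$ exactly once.

\begin{lemma}\label{lem:leave}
The core of $g\alpha$ is not contained in $c$.
\end{lemma}
\begin{proof}
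Suppose that it is. We read the given word for $g$ in the group $G$ of Section \ref{sub:dihedral}, so that Lemma \ref{lem:stab} applies. Any equality that we obtain in $G$ also holds in $A$.

\medskip
\noindent{\bf Case 1: the ends of $\alpha$ coincide.}
Let $\beta$ be the simple loop based at this point of $\partial Y$ and running parallel to $c$. It is disjoint from the $s$-curves, and it is essential because $c$ is nonseparating in $Y$. We have $\alpha=\beta^{\pm k}$, and by assumption $g\alpha$ is a power of $\beta$. Neither $\beta$ nor $g\beta$ is a proper power in the free group $\pi_1(Y)$, so $g\beta=\beta^{\pm1}$. By Lemma \ref{lem:stab}, $g$ is a power of $s$. This is impossible, because $g$ is nontrivial and $s$-reduced.

\medskip
\noindent{\bf Case 2: the ends of $\alpha$ are distinct.}
Orient $\delta$ so that it has the same initial point as $\alpha$. The arcs with these ends whose core lies in $c$ are the images of $\delta$ under the powers of $s$. Hence $\alpha=s^l\delta$ and $gs^l\delta=s^r\delta$ for some integers $l\ne0$ and $r$. By Lemma \ref{lem:stab}, the element $s^{-r}gs^l$ is a power of $t$, so
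\[g=s^rt^js^{-l}\]
for some $j$. This gives a word for $g$ that has at most three syllables and ends with $s$. It cannot be geodesic, because $g$ is $s$-reduced. Therefore $|g|\le2$. The given geodesic word for $g$ does not end with $s$, so
\[g=s^at^b\quad\textrm{with } b\ne0.\]

The curve $c$ has a joint with a $t$-curve of the chain. This joint is different from $P$, so the circuit passes straight through it. By Lemma \ref{lem:cut} with $J=\{t\}$, the core of $t^b\alpha$ contains an edge of colour $t$. By the same lemma with $J=\{s\}$, this edge survives in the core of $s^at^b\alpha=g\alpha$. So this core is not contained in $c$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:block}]
Let $\omega$ be the core of $g\alpha$. It is a reduced edge path in $c_1\cup\dots\cup c_{m-1}$ from $P$ to $P$, and it is a subpath of $g\gamma$ by Lemma \ref{lem:cut}. By Lemma \ref{lem:leave} it contains an edge of some $c_j$ with $j\ne i$. After reversing the numbering of the chain if necessary, we may assume that $j>i$, and we take $j$ as large as possible.

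Consider a maximal nonconstant subpath of $\omega$ consisting of edges of $c_j$. Since $P\notin c_j$, it is preceded and followed by edges of $\omega$. These edges lie on curves of the chain that cross $c_j$, and by the choice of $j$ they lie on $c_{j-1}$. So the subpath starts and ends at the only point of $c_{j-1}\cap c_j$, which is a joint. Being reduced and nonconstant, it runs a nonzero number of times around $c_j$. Together with the two adjacent edges it is a circuit of type $(s,t)$ or $(t,s)$.

Finally, $\omega$ begins with a nonconstant subpath on $c$ that goes from $P$ to a joint, and $P$ is a joint or an entrance of $c$. This is followed by a nonconstant subpath on a $t$-curve that goes from a joint to a joint. By (2) of Lemma \ref{lem:basic}, the path $g\gamma$ is open at $s$ and at $t$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Finishing the proof of Theorem \ref{thm:main}}\label{sec:finish}
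We now assume that $A$ satisfies \eqref{star}. If all labels are finite and at least $3$, then only Case 2 occurs in the following proof.

\begin{prop}\label{prop:induction}
Let $\gamma$ be a path containing a circuit of type $(s,w)$, and let $h\in A$ be $s$-reduced. If $m_{sw}<\infty$, assume in addition that $h$ is $w$-reduced and that $\gamma$ is open at $w$. Then $h\gamma$ contains a circuit.
\end{prop}
\begin{proof}
We use induction on $|h|$. There is nothing to prove if $h=1$. Otherwise let $x^k$ be the last syllable of a geodesic word for $h$. By our assumptions $x\ne s$, and $x\ne w$ if $m_{sw}<\infty$. Note that $\gamma$ is open at $s$ by (2) of Lemma \ref{lem:basic}.

\medskip
\noindent{\bf Case 1: $m_{sx}=\infty$, or $m_{sw}<\infty$ and $m_{wx}=\infty$.}
There is $y\in\{s,w\}$ such that $m_{yx}=\infty$ and $\gamma$ is open at $y$. So $\gamma$ passes straight along a $y$-curve through one of its exits leading to an $x$-curve. This point is an entrance of the $x$-curve. By (1) of Lemma \ref{lem:basic}, the path $x^k\gamma$ contains a circuit of type $(x,y)$. Write $h=h'x^k$. By (1) of Lemma \ref{lem:words}, $h'$ is $x$-reduced. Since $m_{xy}=\infty$, the induction hypothesis applies to $x^k\gamma$ and $h'$.

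\medskip
\noindent{\bf Case 2: $3\le m_{sx}<\infty$.}
We have $x\ne w$. This was noted above if $m_{sw}<\infty$, and otherwise it holds because $m_{sx}\ne m_{sw}$. Write $h=h'g$ as in (2) of Lemma \ref{lem:words}. By Proposition \ref{prop:block} with $t=x$, the path $g\gamma$ contains a circuit of type $(s,x)$ or $(x,s)$, and it is open at $s$ and at $x$. The element $h'$ is both $s$-reduced and $x$-reduced, and $|h'|<|h|$. So for either type of circuit, the induction hypothesis applies to $g\gamma$ and $h'$.

\medskip
\noindent{\bf Case 3: neither of the above.}
Then $m_{sx}=2$. Write $h=h'x^k$. By (3) of Lemma \ref{lem:basic}, the path $x^k\gamma$ still contains a circuit of type $(s,w)$, and by (1) of Lemma \ref{lem:words}, $h'$ is $s$-reduced. If $m_{sw}=\infty$, then the induction hypothesis applies to $x^k\gamma$ and $h'$.

Suppose that $m_{sw}<\infty$. Then $m_{wx}<\infty$, since we are not in Case 1. As $m_{sw}\ge3$ and $m_{sx}=2$, condition \eqref{star} forces $m_{wx}=2$. By the same two lemmas, $x^k\gamma$ is open at $w$ and $h'$ is $w$-reduced. So the induction hypothesis applies in this case too.
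\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $J\subset V$. If the colour of $c$ is not in $J$, then $\delta_c$ is disjoint from $\Lambda_J$, so $A_J$ fixes it.

Conversely, let $h\in A\setminus A_J$. We have to show that $h$ moves one of these test arcs. We may replace $h$ by any element of $hA_J$, so we assume that $|h|$ is minimal in this coset. Let $s^k$ be the last syllable of a geodesic word for $h$, and write $h=h's^k$. By minimality $s\notin J$, and by (1) of Lemma \ref{lem:words}, $h'$ is $s$-reduced.

Let $c$ be any $s$-curve. Its marked point is an entrance, so by (1) of Lemma \ref{lem:basic} the path $s^k\delta_c$ contains a circuit of type $(s,\circ)$. Since $m_{s\circ}=\infty$, Proposition \ref{prop:induction} shows that $h\delta_c=h's^k\delta_c$ contains a circuit. The path $\delta_c$ contains none, so $h\delta_c\ne\delta_c$.

For $J=\emptyset$ this says that every nontrivial element of $A$ moves some test arc. Hence $\rho$ is faithful.
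\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proofs of Theorems \ref{thm:embed} and \ref{thm:app}}\label{sec:app}

\begin{proof}[Proof of Theorem \ref{thm:embed}]
Let $\Sigma$ be a plumbing for $A$, which exists by Lemma \ref{lem:exist}. Let $\Sigma'$ be obtained by attaching bands to $\partial\Sigma$ away from the ends of the test arcs, and extend the action of $A$ by the identity on the bands. The surface $\Sigma'$ deformation retracts to a graph containing $\Lambda$, so distinct paths in $\Lambda$ are not homotopic in $\Sigma'$. Therefore the conclusion of Theorem \ref{thm:main} holds for the action on $\Sigma'$.

By attaching bands we can make the surface connected, then make its boundary connected, and then add any number of handles or crosscaps. In this way we obtain $S_{g,1}$ and $N_{g,1}$ for all sufficiently large $g$. This gives the first two embeddings.

For $g\ge1$, gluing a one-holed torus to $S_{g,1}$ induces an embedding of $\mcg(S_{g,1},\partial S_{g,1})$ in $\mcg(S_{g+1})$, by \cite[Theorem 3.18]{FM}. This gives the third embedding.

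Finally, take $\Sigma'=S_{g,1}$ and let $F=\pi_1(\Sigma')\cong F_{2g}$, with the base point on the boundary. Connect the ends of each test arc $\delta_c$ to the base point by arcs of $\partial\Sigma'$, and let $u_c\in F$ be the resulting element. The group $A$ acts on $F$ by automorphisms. It fixes $\partial\Sigma'$ pointwise, so an element of $A$ fixes $u_c$ if and only if it fixes $\delta_c$. Hence for every $J\subset V$ we have
\begin{equation}\label{eq:fix}
A_J=\{h\in A\mid h(u_c)=u_c\ \textrm{ for all curves $c$ whose colour is not in $J$}\}.
\end{equation}
Taking $J=\emptyset$, we see that $A\to\aut(F)$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:app}]
We keep the notation of the previous proof and use the standard argument for automorphism groups of free groups, which goes back to Baumslag \cite{Baumslag}. Fix a prime $p$. For every $u\in F\setminus\{1\}$ there is a characteristic subgroup $K$ of $F$ such that $u\notin K$ and $F/K$ is a finite $p$-group.

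(1) Let $J\subset V$ and $h\in A\setminus A_J$. By \eqref{eq:fix} there is a curve $c$ such that $A_J$ fixes $u_c$ and $h(u_c)\ne u_c$. Choose $K$ as above with $h(u_c)u_c^{-1}\notin K$. The stabiliser in $A$ of the element $u_cK$ of the finite group $F/K$ has finite index, contains $A_J$, and does not contain $h$. Thus $A_J$ is separable, and so are its conjugates. For $J=\emptyset$ this means that $A$ is residually finite.

(2) Let $A_p$ be the kernel of the action of $A$ on $H_1(F;\Z/p)$. It has finite index in $A$. For every $K$ as above, $A_p$ acts trivially on the Frattini quotient of $F/K$. By a classical theorem of P.~Hall, the automorphisms of a finite $p$-group with this property form a $p$-group. By the proof of (1) with $J=\emptyset$, each nontrivial element of $A_p$ acts nontrivially on some $F/K$. Hence $A_p$ is residually a finite $p$-group.

(3) A finitely generated residually finite group is Hopfian by Mal'cev's theorem, and its automorphism group is residually finite by \cite{Baumslag}.
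\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
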